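\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Fut}{Fut}
\newcommand{\Autr}{\operatorname{Aut}_{\mathrm{red}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\scO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ft}{\mathfrak{t}}
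\newcommand{\bE}{\mathbf{E}}
\newcommand{\FS}{\omega_{\mathrm{FS}}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\title[The cscK condition without a polarisation]{The constant scalar curvature K\"ahler condition in families without a polarisation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In any smooth holomorphic family of compact K\"ahler manifolds, we show that the fibres admitting a constant scalar curvature K\"ahler metric form a constructible set. This set is Zariski open when the reduced automorphism groups have constant dimension. No line bundle or K\"ahler class is assumed to extend over the family. The same holds for extremal metrics, and for a prescribed class when one does extend, which strengthens a theorem of Dervan.

We move classes between fibres by the parallel transport of Demailly--P\u{a}un. This preserves the existence of canonical metrics away from an analytic subset, because instability is detected by ideals lying in finitely many proper families.
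\end{abstract}

\maketitle

\section{Introduction}

Let $\pi:\X\to B$ be a smooth proper morphism of reduced complex spaces, whose fibres $X_b$ are connected K\"ahler manifolds. We ask which fibres carry a constant scalar curvature K\"ahler (cscK) metric. If the family is algebraic, is polarised by a line bundle $\mathcal L$, and has finite automorphism groups, Dervan proved that the fibres with a cscK metric in $c_1(\mathcal L_b)$ form a countable intersection of Zariski open sets \cite[Theorem 1.1]{Der}.

We drop all three hypotheses, and we remove the countable intersection. Set
$$B_{\mathrm{cscK}}=\{b\in B: X_b \text{ admits a cscK metric in some K\"ahler class}\},$$
and define $B_{\mathrm{ext}}$ in the same way using extremal metrics. Write $\Autr(X)$ for the connected group generated by the holomorphic vector fields with zeros. For a polarised manifold $(X,L)$, this group is trivial exactly when $\operatorname{Aut}(X,L)$ is finite.

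\begin{theorem}\label{main}
The sets $B_{\mathrm{cscK}}$ and $B_{\mathrm{ext}}$ are constructible. If $\dim\Autr(X_b)$ is independent of $b$, their complements are closed analytic subsets of $B$.
\end{theorem}

The second statement fails when the dimension jumps, as Tian's deformations of the Mukai--Umemura threefold show \cite{Tia}. These have $b_2=1$, so the freedom to choose the class does not help.

Theorem \ref{main} does not reduce to a statement about a fixed cohomology class. When $h^{2,0}\neq0$, a K\"ahler class typically remains of type $(1,1)$ only over a proper analytic subset of $B$, and in the twistor family of a K3 surface this subset is finite. We therefore have to find the right class on each fibre. Demailly--P\u{a}un proved that the K\"ahler cones of very general fibres are identified by parallel transport for the $(1,1)$-part of the Gauss--Manin connection \cite{DP}. The same is true of the cscK classes.

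\begin{theorem}\label{cones}
Suppose that $B$ is a connected manifold and that each $\Autr(X_b)$ is trivial. There is a countable union $B'$ of nowhere dense, locally closed analytic subsets of $B$ such that the parallel transport of a cscK class on any fibre, along any path ending outside $B'$, is a cscK class.
\end{theorem}

A class which does extend over the family is its own parallel transport. In this case the argument also allows singular fibres, and so it applies to compactified algebraic families.

\begin{theorem}\label{fixed}
Let $\pi:\X\to B$ be a proper morphism of reduced complex spaces, smooth with connected fibres over a Zariski open set $B^\circ$, and let $\Omega$ be a K\"ahler form on $\X$. The set of $b\in B^\circ$ for which $[\Omega|_{X_b}]$ contains a cscK (respectively, extremal) metric is constructible in $B$. It is Zariski open in $B$ if $\dim\Autr(X_b)$ is constant on $B^\circ$. For a smooth polarised algebraic family, both conclusions hold in the algebraic Zariski topology.
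\end{theorem}

The last sentence contains Dervan's theorem, with ``very general'' improved to ``Zariski open''. Other closely related results are Zariski openness for K\"ahler--Einstein Fano manifolds with finite automorphism group, due to Donaldson and Odaka \cite{Don,Oda} (see \cite{BLX} for the algebraic theory), and for polarised surfaces in the controlled cone, due to Zhang--Zhou \cite{ZZ}. Openness in the Euclidean topology is classical \cite{FS,LS,RST}, and we use it.

The proof has three steps. First, if a fibre has no canonical metric, we approximate a destabilising geodesic ray by a multiplier ideal of uniformly bounded exponent. Second, we show that such ideals can be resolved in finitely many families which are proper over $B$. Third, outside an analytic subset of $B$, we deform the resolution to a fibre known to have a canonical metric, and obtain a contradiction.

Several of the tools come from earlier work. We measure instability by a variant of the $K^\beta$ energy of Darvas--Zhang \cite{DZ}, which rests on Berman's quantisation \cite{Ber}. Proposition \ref{quant} and Lemma \ref{slopes} are modelled on their comparison and slope results. The variant uses the observation of Boucksom--Jonsson that the Ricci energy arises by varying the class in the direction $K_X$ \cite{BJ}. Approximating rays by multiplier ideals is due to Berman--Boucksom--Jonsson \cite{BBJ}, and using entropy to control the error is due to Li \cite{Li}. The boundedness argument combines a degree estimate of Fulton and Ein--Lazarsfeld \cite{EL} with a weak form of the discrepancy estimate of Trusiani and Boucksom \cite{Tru}. Unlike \cite{Der}, we rely on the analytic criterion for existence rather than on the Yau--Tian--Donaldson correspondence. We make no claim about non-K\"ahler fibres, or about metrics on singular ones.

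\subsection*{Notation}
The Zariski topology is the analytic one unless stated otherwise. A set is \emph{constructible} if it is locally a finite Boolean combination of analytic sets. Such a set has analytic closure, and its image under a proper holomorphic map is constructible (the Chevalley--Remmert theorem) \cite{Loj}. We set $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and $\log|z|^2$ has Lelong number one. Log resolutions of an ideal $\fa$ are projective, and are isomorphisms away from its cosupport. On a log resolution, $D_\fa$ is the divisor defined by $\fa$. Pullbacks are usually omitted, and paths are piecewise smooth.

\section{Preliminaries}

\subsection{Extremal metrics and coercivity}\label{sec:energy}
Let $X$ be a compact K\"ahler manifold of dimension $n$, let $\alpha$ be a K\"ahler class with $V=\alpha^n$, and let $T\subset\Autr(X)$ be a compact torus with Lie algebra $\ft$.

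\begin{definition}
The class $\alpha$ is \emph{$T$-stable} if $T$ is a maximal compact torus of $\Autr(X)$ and $\alpha$ contains an extremal metric.
\end{definition}

This metric is cscK exactly when the Futaki invariant $\Fut\in\ft^*$ vanishes.

Choose a $T$-invariant K\"ahler form $\omega\in\alpha$ and a $T$-invariant volume form $\mu$, and put $\theta=dd^c\log\mu\in c_1(K_X)$. Fix $c\geq1$ such that
\begin{equation}\label{cbound}
-c\omega\leq\theta\leq c\omega,\quad\text{and $\omega$-psh functions have Lelong numbers at most $c$.}
\end{equation}
In Sections \ref{sec:energy} and \ref{sec:quant}, a \emph{uniform} constant depends only on $n$, $c$ and the stated parameters, and $C$ denotes such a constant. A term $O(1)$ may depend on everything except the potentials involved.

Let $\cH$ be the space of K\"ahler potentials, $\cH^T$ its invariant part and $\mathcal E^1$ its finite energy completion. Write $\omega_\phi=\omega+dd^c\phi$, $\MA(\phi)=V^{-1}\omega_\phi^n$, and
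\begin{gather*}
E(\phi)=E_\omega(\phi)=\frac1{(n+1)V}\sum_{j=0}^n\int\phi\,\omega_\phi^j\wedge\omega^{n-j},\qquad J(\phi)=\sup\phi-E(\phi),\\
I(\phi,\psi)=\int(\phi-\psi)(\MA(\psi)-\MA(\phi)),\qquad R(\phi)=\frac{d}{du}\Big|_{u=0}E_{\omega+u\theta}(\phi).
\end{gather*}
The differential of $R$ is $nV^{-1}\theta\wedge\omega_\phi^{n-1}$ minus the multiple of $\MA(\phi)$ with the same mass, so $|R|\leq CJ$. With $\Ent(\nu)=\int\log(\nu/\mu)\,\nu$, the Mabuchi functional is $M(\phi)=\Ent(\MA(\phi))+R(\phi)$. We use the standard inequalities
\begin{align}
E(\psi)&\leq E(\phi)+\int(\psi-\phi)\MA(\phi)-\tfrac1{n+1}I(\phi,\psi),\label{concave}\\
\int f\,d\nu&\leq\Ent(\nu)+\log\int e^f d\mu,\label{entropy}
\end{align}
where $\nu$ is a probability measure \cite{BBEGZ}.

For $\phi\in\cH^T$, let $m_\phi:X\to\ft^*$ be the moment map of $\omega_\phi$ with mean zero. Its image is independent of $\phi$, and so is the norm $\|\xi\|=\sup|m_\phi^\xi|$ on $\ft$. Let $\bE:\cH^T\to\ft^*$ be the primitive of $m_\phi\MA(\phi)$ with $\bE(0)=0$, and let $N(\phi)$ be the dual norm of $\bE(\phi)$. Integrating along a segment gives
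\begin{equation}\label{Nbound}
|N(\psi)-N(\phi)|\leq E(\psi)-E(\phi)\quad\text{if }\psi\geq\phi.
\end{equation}
In particular $N\leq J$. The map $\bE$ extends continuously to invariant potentials in $\mathcal E^1$, and is affine along geodesics \cite{BWN,AJL}.

An element $\xi\in\ft$ acts on $\cH^T$ by the time-one flow of $\dot\phi=m_\phi^\xi$, which pulls $\omega_\phi$ back by an element of $T_\C$. We have $|\xi\cdot\phi-\phi|\leq\|\xi\|$. The action preserves $E$, adds $\Fut(\xi)$ to $M$, and adds $\langle\xi,\cdot\rangle$ to $\bE$, where $\langle\ ,\ \rangle$ is the Futaki--Mabuchi inner product. The relative Mabuchi functional $M^{\mathrm{rel}}$ is the invariant functional obtained by subtracting a linear function of $\bE$ from $M$. If $T$ is maximal, then $\alpha$ contains an extremal metric if and only if
\begin{equation}\label{coercive}
M^{\mathrm{rel}}(\phi)\geq\sigma\inf_{\xi\in\ft}J(\xi\cdot\phi)-O(1)\quad\text{on $\cH^T$, for some $\sigma>0$.}
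\end{equation}
See \cite{CC,He,AJL}, and \cite[Theorem 3.51]{BJT} for this formulation.

\begin{proposition}\label{criterion}
\leavevmode
\begin{enumerate}[(i)]
\item If $\alpha$ is $T$-stable, then $M+\Lambda N\geq\sigma J-O(1)$ on $\cH^T$ for some $\sigma,\Lambda>0$.
\item Otherwise, for each $L>0$ there is a $T$-invariant psh geodesic ray $(\phi_s)_{s\geq0}$ in $\mathcal E^1$ with
$$\phi_0=0,\quad \sup\phi_s=0,\quad E(\phi_s)=-Ls,\quad N(\phi_s)=0,\quad M(\phi_s)\leq M(0).$$
\end{enumerate}
\end{proposition}

\begin{proof}
(i) If $\phi=\xi\cdot\psi$, then $\|\xi\|$ is at most a fixed multiple of $N(\phi)+N(\psi)\leq N(\phi)+J(\psi)$. The same is then true of $J(\phi)\leq J(\psi)+\|\xi\|$. Now use \eqref{coercive}.

(ii) Suppose that $M\geq\sigma J-O(1)$ on $\{N=0\}$ for some $\sigma>0$. This set meets every $\ft$-orbit, so \eqref{coercive} holds. If $T$ lay in a larger torus $T'$, we could flow a $T'$-invariant metric with $N=0$ by a nonzero $\xi\in\ft'$ orthogonal to $\ft$ with $\Fut(\xi)\leq0$. Then $N$ would stay zero and $M$ would not increase, while $J\to\infty$. So $T$ is maximal and $\alpha$ is $T$-stable, contrary to assumption.

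There are therefore $\psi_j\in\cH^T$ with $\sup\psi_j=N(\psi_j)=0$ and $M(\psi_j)\leq J(\psi_j)/j-j$. As $M\geq-CJ-O(1)$, we have $J(\psi_j)\to\infty$. Along the geodesic from $0$ to $\psi_j$, the functionals $\sup$, $E$ and $\bE$ are affine, and $M$ is convex \cite{BB}. Parametrise it so that $E=-Ls$. Sets of bounded entropy are strongly compact \cite{BBEGZ} and $M$ is lower semicontinuous. So, as in \cite{BBJ}, a subsequence converges to the required ray.
\end{proof}

We also need a Moser--Trudinger inequality (compare \cite{DGL}) with an explicit leading constant.

\begin{lemma}\label{MT}
For $p\geq1$ and $\phi\in\mathcal E^1$ with $\sup\phi=0$,
$$\log\int e^{-p\phi}d\mu\leq p(n+1)(2cp)^nJ(\phi)+O(1).$$
\end{lemma}

\begin{proof}
By approximation we may take $\phi\in\cH$. Put $q=2cp$ and solve $\MA(\psi)=e^{\psi-q\phi}\MA(\phi)$ by the Aubin--Yau theorem. At a maximum of $\psi-q\phi$ we have $\omega_\psi\leq q\omega_\phi$. Hence $\psi\leq q\phi+n\log q$ and $\MA(\psi)\leq q^n\MA(\phi)$ everywhere. Jensen's inequality gives $\int(\psi-q\phi)\MA(\psi)\geq0$, so
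$$\sup\psi\geq q^{n+1}\int\phi\MA(\phi)\geq-(n+1)q^{n+1}J(\phi).$$
Finally, $\int e^{-(\psi-\sup\psi)/2c}d\mu=O(1)$ by \eqref{cbound} and Skoda's uniform integrability theorem.
\end{proof}

\subsection{A quantised Mabuchi functional}\label{sec:quant}
For $\beta\geq2c$, let $E_\beta$ and $V_\beta$ be the energy and volume of the K\"ahler form $\omega+\theta/\beta$. For smooth $f$ set
$$G_\beta(f)=\sup_v\Big(\beta E_\beta(v)-\log\int e^{\beta(v-f)}d\mu\Big),$$
where $v$ runs over bounded $(\omega+\theta/\beta)$-psh functions. By concavity of $E_\beta$ and Jensen's inequality, the supremum is attained at the smooth solution of
\begin{equation}\label{AY}
V_\beta^{-1}(\omega+\theta/\beta+dd^cv)^n=e^{\beta(v-f)}\mu,
\end{equation}
and then $G_\beta(f)=\beta E_\beta(v)$. Define $M_\beta=G_\beta-\beta E$ on $\cH$.

\begin{proposition}\label{quant}
\leavevmode
\begin{enumerate}[(i)]
\item For each $\eta>0$ there is a uniform $\beta_0$ such that, for $\beta\geq\beta_0$, smooth $f$ and $\phi\in\mathcal E^1$,
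$$G_\beta(f)\leq\beta E(\phi)+M(\phi)+\eta J(\phi)+\beta\int(f-\phi)\MA(\phi)+O(1).$$
\item If $\alpha$ is $T$-stable, there are $\sigma,\Lambda>0$ such that $M_\beta+\Lambda N\geq\sigma J-O(1)$ on $\cH^T$ for every sufficiently large $\beta$.
\end{enumerate}
\end{proposition}

\begin{proof}
We begin with two estimates for $\phi,\psi\in\cH$ with supremum zero. For $e=\pm c$, expand $E_{\omega+u\theta}((1+eu)\psi)$ using
$$\omega+u\theta+(1+eu)dd^c\psi=\omega_\psi+u(\theta+e\omega_\psi-e\omega).$$
The numerator is a polynomial in $u$ with coefficients bounded by $CVJ(\psi)$, and the volume in the denominator is at least $2^{-n}V$ for $0\leq u\leq1/2c$. Taylor's theorem gives
\begin{equation}\label{taylor}
\Big|\beta E_\beta((1+e/\beta)\psi)-\beta E(\psi)-R(\psi)-e\int\psi\MA(\psi)\Big|\leq\frac C\beta J(\psi).
\end{equation}

Next let $\chi=(\phi+\psi)/3$ and $\Delta=\int|\phi-\psi|\MA(\chi)$. Since $\omega,\omega_\phi,\omega_\psi\leq3\omega_\chi$, the values of $J$ and $R$ at $\phi$ and $\psi$ differ by at most $C\Delta$. So do those of $N$, when defined. Integration by parts also gives $|\int\psi(\MA(\psi)-\MA(\phi))|\leq C\Delta$. We claim that for each $\delta>0$ there is a uniform $C_\delta$ with
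\begin{equation}\label{holder}
\Delta\leq\delta J(\phi)+C_\delta I(\phi,\psi)+O(1).
\end{equation}
Put $S=J(\phi)+J(\psi)$. As $|\phi|,|\psi|\leq3|\chi|$ and $E$ is concave, the numbers $I(0,\chi)$, $I(\phi,\chi)$ and $I(\psi,\chi)$ are at most $CS$. Write $\|dg\|^2=V^{-1}\int dg\wedge d^cg\wedge\omega_\chi^{n-1}$. Then $\|d\chi\|^2\leq CS$, and \cite[Lemma 1.9]{BBEGZ} gives $\|d(\phi-\psi)\|^2\leq CI(\phi,\psi)^{2a}S^{1-2a}$ with $a=2^{-n}$. By integration by parts and Cauchy--Schwarz,
$$\Delta\leq\int|\phi-\psi|\MA(0)+C\|d(\phi-\psi)\|\,\|d\chi\|\leq O(1)+CI(\phi,\psi)^aS^{1-a}.$$
Young's inequality and $S\leq2J(\phi)+C\Delta$ now give \eqref{holder}.

(i) By \cite{BDL} we may approximate $\phi$ strongly by smooth potentials with convergent entropy, so assume that $\phi\in\cH$ and $\sup\phi=0$. Normalise the maximiser $v$ to have supremum zero, and write $v=(1+c/\beta)\psi$, so that $\psi\in\cH$. Applying \eqref{entropy}, then \eqref{taylor} and \eqref{concave}, we get
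\begin{align*}
G_\beta(f)&\leq\beta E_\beta(v)+\Ent(\MA(\phi))+\beta\int(f-v)\MA(\phi)\\
&\leq\beta E(\phi)+M(\phi)+\beta\int(f-\phi)\MA(\phi)+C\Delta+\frac C\beta J(\phi)-\frac{\beta I(\phi,\psi)}{n+1}.
\end{align*}
Conclude by \eqref{holder}.

(ii) Let $\phi\in\cH^T$ have supremum zero. Solve \eqref{AY} with $f=\phi$, and use Yau's theorem to write the resulting measure as $\MA(\psi)$, with $\psi\in\cH^T$ and $\sup\psi=0$. The function $v'=(1-c/\beta)\psi$ is $(\omega+\theta/\beta)$-psh, so concavity gives
$$G_\beta(\phi)\geq\beta E_\beta(v')+\Ent(\MA(\psi))+\beta\int(\phi-v')\MA(\psi).$$
By \eqref{taylor} and \eqref{concave},
$$M_\beta(\phi)\geq M(\psi)-\frac C\beta J(\psi)+\frac{\beta I(\phi,\psi)}{n+1}.$$
Apply Proposition \ref{criterion}(i) to $\psi$, and use \eqref{holder} to replace $J(\psi)$ and $N(\psi)$ by $J(\phi)$ and $N(\phi)$. For large $\beta$ this proves the claim with $\sigma$ halved.
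\end{proof}

\subsection{Parallel transport and cycle spaces}\label{sec:transport}
The volume $\vol(\gamma)$ of a big $(1,1)$-class is the largest non-pluripolar mass of a closed positive current in $\gamma$. It is attained by currents with minimal singularities \cite{BEGZ}. Other classes have volume zero.

Consider a smooth family of compact K\"ahler $n$-folds over a connected manifold. A real $(1,1)$-class is \emph{parallel} along a path if its Gauss--Manin derivative lies in $H^{2,0}\oplus H^{0,2}$. Parallel transport commutes with pullback by morphisms of families, and flat $(1,1)$-classes are parallel. We use five facts.

\begin{enumerate}
\item[(P1)] Intersection numbers of parallel classes are constant, for reasons of type.
\item[(P2)] There is a countable union of proper analytic subsets such that the transport of a K\"ahler class along a path ending outside it is K\"ahler \cite[Theorem 0.9]{DP}. The starting point is unrestricted, since being K\"ahler is an open condition.
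\item[(P3)] The volume is continuous on each fibre, upper semicontinuous in the family, and equal to $\gamma^n$ for nef $\gamma$. For big $\gamma$ it is the supremum of $(\gamma-aD_\fa)^n$ over ideals $\fa$ and $a>0$ with $\gamma-aD_\fa$ nef \cite{Bou}.
\end{enumerate}
For the other two, suppose that a compact torus $T$ acts holomorphically on the family, as a subgroup of $\Autr$ of each fibre.
\begin{enumerate}
\item[(P4)] Among pairs consisting of a fibre and a $(1,1)$-class, $T$-stability is open in the Euclidean topology \cite{LS,RST}. Maximality of $T$ persists because the kernel of the Lichnerowicz operator on invariant functions cannot grow.
\item[(P5)] Moment maps of a parallel class can be normalised along the path so that its equivariant intersection numbers, with itself and with equivariant line bundles on the family, are constant. In particular, transport between K\"ahler classes preserves the Duistermaat--Heckman measure, the norm on $\ft$, and $\Fut$.
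\end{enumerate}
To see (P5), trivialise the family equivariantly along the path and choose invariant closed $(1,1)$-forms $\omega_u$ in the classes. Then $\dot\omega_u=\zeta+\bar\zeta+d\rho$, with $\zeta$ a holomorphic $2$-form and $\rho$ invariant. For $\xi\in\ft$, the form $\iota_\xi(\zeta+\bar\zeta)$ is exact and is the real part of a holomorphic $1$-form, so it vanishes. After adjusting constants, the derivative of the equivariant class is thus represented by $\zeta+\bar\zeta$ with zero moment map. This contributes nothing, again for reasons of type.

A \emph{relative K\"ahler form} for a proper morphism $\W\to S$ will mean a Hermitian form on $\W$ whose restrictions $\omega_s$ to the fibres are K\"ahler, such that $s\mapsto[\omega_s]$ is induced by a continuous map from $S$ to a finite-dimensional subspace of $H^2(\W,\R)$. Over relatively compact subsets of the base, such forms persist under base change, fibre products and composition with projective morphisms.

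\begin{lemma}\label{cycles}
If $\W\to S$ has a relative K\"ahler form, then its relative Barlet cycle space has countably many irreducible components, each proper over $S$. The cycles of bounded volume over a compact subset of $S$ lie in finitely many components.
\end{lemma}

\begin{proof}
This is standard \cite{Fuj,DP}. By Bishop's theorem, the cycles of bounded volume over a compact set form a compact set. On an irreducible component the homology class in $\W$ is constant, so the volume is bounded over compact subsets of $S$.
\end{proof}

\section{Main results}

\subsection{Models and their slopes}
We keep the notation of Section \ref{sec:energy}. Let $t$ be the coordinate on $\pr^1$, let $s=-\log|t|^2$, and let $h=[\FS]$ be the class of a point.

\begin{definition}
A \emph{model} of $(X,\alpha)$ is a smooth $T\times S^1$-equivariant modification $Y\to X\times\pr^1$ which is an isomorphism away from the fibre $Y_0$ over $t=0$, together with a K\"ahler class $\A=\alpha+\lambda h-D$. Here $\lambda\in\R$, and $D$ is an $\R$-divisor supported on $Y_0$.
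\end{definition}

Choose an invariant K\"ahler form $\Omega_Y\in\A$ and write $\Omega_Y+[D]=\omega+\lambda\FS+dd^c\Psi$. The restrictions $\Psi_s$ to the fibres over $t\neq0$ lie in $\cH^T$. Let $m$ be the $T$-moment map of $\Omega_Y$ with mean zero on these fibres. Define
\begin{gather*}
J(Y,\A)=\frac{\A\cdot\alpha^n}V-\frac{\A^{n+1}}{(n+1)V},\qquad N(Y,\A)=\Big\|\frac1{(n+1)V}\int_Ym\,\Omega_Y^{n+1}\Big\|,\\
M_\beta(Y,\A)=\frac\beta{n+1}\Big(\frac{\vol(\A+K_{Y/\pr^1}/\beta)}{V_\beta}-\frac{\A^{n+1}}V\Big).
\end{gather*}
The \emph{slope} of a function of $s$ is the limit of its quotient by $s$ as $s\to\infty$.

\begin{lemma}\label{slopes}
The slopes of $J(\Psi_s)$ and $N(\Psi_s)$ are $J(Y,\A)$ and $N(Y,\A)$. The slope of $M_\beta(\Psi_s)$ exists and is at most $M_\beta(Y,\A)$. If $D\leq\lambda Y_0$, it is at least $M_\beta(Y,\A)-1$.
\end{lemma}

\begin{proof}
Let $\omega'$ be a K\"ahler form of volume $V'$ on $X$, and let $v$ be a locally bounded $S^1$-invariant $(\omega'+\lambda\FS)$-psh function on $\{t\neq0\}$. The fibre integral of $(\omega'+\lambda\FS+dd^cv)^{n+1}$ is $(n+1)V'(\lambda\FS+dd^cE_{\omega'}(v_s))$. Hence
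\begin{equation}\label{massslope}
\text{slope of }E_{\omega'}(v_s)=\frac1{(n+1)V'}\int_{t\neq0}(\omega'+\lambda\FS+dd^cv)^{n+1}-\lambda.
\end{equation}
This, and the analogous formulae for $\bE$ \cite{BWN} and for $\int\Psi_s\MA(0)=\sup\Psi_s+O(1)$, give the first sentence.

Fix an invariant volume form $dV$ on $Y$. Relate functions $v$ and $w$ on $Y\setminus Y_0$ by
\begin{equation}\label{vw}
e^{\beta w}dV=e^{\beta(v-\Psi)}\mu\wedge\FS.
\end{equation}
Then $\omega+\theta/\beta+\lambda\FS+dd^cv=\Xi+dd^cw$, for a fixed smooth form $\Xi$ on $Y$ in the class $\A+K_{Y/\pr^1}/\beta$.

For the upper bound, let $v$ solve \eqref{AY} on each fibre, with $f=\Psi_s$. Then $\Xi+dd^cw\geq0$ off $Y_0$, by the maximum principle argument of Schumacher and P\u{a}un \cite{Pau}, which we recall. A local potential $g$ of this form satisfies $\log\det(g_{i\bar j})=\beta(g-g')$ with $g'$ psh, where $i,j$ are fibre indices. Let $a$ be the least value of the form on lifts of $\partial_t$. At a minimum of $a$ on a fibre, choose fibred coordinates with $g_{t\bar j}=g_{ti\bar j}=0$. Then $g_{t\bar t}\geq a$ also has a fibrewise local minimum there, so $0\leq g^{i\bar j}g_{t\bar ti\bar j}=\beta(a-g'_{t\bar t})\leq\beta a$.

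Each measure $e^{\beta(v_s-\Psi_s)}\mu$ has mass one, so $e^{\beta w}|t|^{2\epsilon-2}$ is integrable near $Y_0$ for every $\epsilon>0$. Near a smooth point of the support $\{y=0\}$ of $Y_0$, the sub-mean value inequality bounds this function by a multiple of $|y|^{-2}$, and hence of $|t|^{-2}$. Thus $\beta w+\epsilon\log|t|^2$ is bounded above there for every $\epsilon$, and the maximum principle shows that $w$ is too. So $w$ extends as a $\Xi$-psh function across these points, and then across the remaining set of codimension two. Its mass off $Y_0$ is therefore at most $\vol[\Xi]$. Since $G_\beta(\Psi_s)=\beta E_\beta(v_s)$, formula \eqref{massslope} gives the upper bound.

If $D\leq\lambda Y_0$, then $[\Xi]$ contains the positive current $\omega+\theta/\beta+[\lambda Y_0-D+K_{Y/X\times\pr^1}/\beta]$. So the largest nonpositive $\Xi$-psh function $w$ is invariant and locally bounded off $Y_0$, with mass $\vol[\Xi]$ there. Define $v$ by \eqref{vw}. As $\int e^{\beta w}dV<\infty$, we have $\int_Xe^{\beta(v_s-\Psi_s)}d\mu\leq e^s$ along a sequence $s\to\infty$. Along it $G_\beta(\Psi_s)\geq\beta E_\beta(v_s)-s$, and \eqref{massslope} gives the lower bound.
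\end{proof}

\subsection{Ideals of bounded level}\label{sec:bounded}
Let $\W\to B$ be a proper morphism from a manifold onto a ball, with a relative K\"ahler form. Assume it is smooth, with connected fibres $W_b$ of dimension $d$, over a dense Zariski open set $B^\circ$. Fix a smaller ball $U\Subset B$.

We allow a \emph{meromorphic action} of a torus $(S^1)^r$. This means a holomorphic action of $(\C^*)^r$ over $B^\circ$ which preserves each fibre, is effective and has a fixed point on each fibre, and whose graph has analytic closure in $(\pr^1)^r\times\W\times\W$.

\begin{definition}
A nonzero coherent ideal $\fa$ on $W_b$, for $b\in B^\circ$, has \emph{level at most $\ell$} if $\ell[\omega_b]-D_\fa$ is nef on a log resolution.
\end{definition}

Every nonzero ideal has finite level. A \emph{family of modifications} consists of a manifold $S$ proper over a neighbourhood of $\overline U$, a dense Zariski open set $S^\circ$ lying over $B^\circ$, and a projective morphism from a manifold $\Y$ to $\W\times_BS$. We require that $\Y$ be smooth over $S^\circ$, and that its fibres there be modifications of the corresponding $W_b$.

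\begin{theorem}\label{bounded}
For each $\ell$ there are finitely many families of modifications, each equivariant over $S^\circ$ and carrying there a relative simple normal crossing divisor outside which it is an isomorphism, with the following property. For every invariant ideal $\fa$ of level at most $\ell$ on a fibre over $U\cap B^\circ$, some member of these families is a log resolution of $\fa$, with divisor the support of $D_\fa$.
\end{theorem}

\begin{proof}
We will shrink the neighbourhood of $\overline U$ finitely many times without comment. We use the following principle.

\smallskip
$(*)$ \emph{Let $\Y\to S$ be a family of modifications, let $S'\to S$ be proper, and let $\I$ be a coherent ideal on $\Y\times_SS'$. Then the nonzero restrictions of $\I$ to fibres over $S^\circ$ have log resolutions lying in finitely many families, with relative simple normal crossing divisors.}
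\smallskip

Indeed, resolve $S'$, resolve the main component of the total space, and principalise $\I$ \cite{Wlo}. By generic smoothness this works over a dense Zariski open subset of $S'$. The complement is handled by induction on dimension.

\emph{Step 1: numerical bounds.} Let $\sum r_FF$ be the divisor defined by $\fa$ on its normalised blowup. We call the $F$ its Rees divisors. Let $Y\to W_b$ belong to a fixed family of modifications, and give this family a relative K\"ahler form dominating that of $\W$. If $H$ is $\ell$ times its class on $Y$, then $H-D_\fa$ is nef on the normalised blowup of $\fa\scO_Y$, where each $F$ also appears. Let $Z_F$ be the centre of $F$ on $Y$, of dimension $e_F$. Then
\begin{equation}\label{degree}
H^d\geq H^d-(H-D_\fa)^d=\sum_{j=0}^{d-1}D_\fa\cdot H^j\cdot(H-D_\fa)^{d-1-j}\geq\sum_Fr_F\,H^{e_F}\cdot Z_F.
\end{equation}
The last inequality keeps only the term $j=e_F$ for each $F$, and uses that $-D_\fa$ has positive integer degree on a general fibre of $F\to Z_F$.

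The left side of \eqref{degree} is bounded in the family. The volumes of subvarieties are bounded below by a positive constant, by Lelong's inequality. Hence $\sum r_F$ and the volumes of the $Z_F$ are bounded.

Write $k_Y(F)\geq0$ for the discrepancy of $F$ over $Y$. It is an integer, which vanishes exactly when $Z_F$ is a divisor. At a general point of $F$ we can choose local sections $g_0,\dots,g_{d-1}$ of $\fa$ such that $g_0=y^{r_F}$ and the functions $y,g_1/g_0,\dots,g_{d-1}/g_0$ are coordinates. This is because $F$ is finite over its image in the blowup. The form $dg_0\wedge\dots\wedge dg_{d-1}$ comes from $W_b$, and vanishes to order exactly $dr_F-1$ along $F$. So $k_{W_b}(F)<dr_F$, and $\sum_Fk_{W_b}(F)$ is bounded.

\emph{Step 2: extracting the Rees divisors.} Suppose that each $\fa$ has been assigned a modification $Y$ from one of finitely many families, starting with $Y=W_b$. If $\sum k_Y(F)>0$, choose a centre $Z_F$ of codimension at least two. By Step 1 and Lemma \ref{cycles}, these centres lie in finitely many proper components of relative cycle spaces. Apply $(*)$ to the ideal of the support of the universal cycle.

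We obtain modifications $Y'\to Y$, in finitely many families, on which the preimage of $Z_F$ is a divisor. This preimage lies in the support of $K_{Y'/Y}$, so $k_{Y'}(F)<k_Y(F)$. No other discrepancy increases. After a bounded number of repetitions, every Rees divisor of $\fa$ is a divisor on $Y$.

\emph{Step 3: recovering the ideal.} The integral closure $\overline\fa$ is now the direct image of $\scO_Y(-\sum r_FF)$. By \eqref{degree} the divisors $\sum r_FF$ have bounded volume. Passing to cycle spaces and stratifying, we may assume they are the fibres of a divisor $\mathcal D$ on $\Y$. Let $\I$ be the coherent ideal of functions on $\W\times_BS$ whose pullback vanishes on $\mathcal D$.

By generic flatness \cite{Fri}, applied to all higher direct images of $\scO_\Y(-\mathcal D)$, the formation of $\I$ commutes with restriction to fibres over a dense Zariski open set. After further stratification, each $\overline\fa$ is therefore a fibre of one of finitely many ideals $\I$.

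Invariance of a fibre of $\I$ is a constructible condition on $S$. To see this, compare the two pullbacks of $\I$ to the closure of the graph of the action, using generic flatness and the Chevalley--Remmert theorem. So we may stratify once more and keep only invariant ideals. Finally apply $(*)$ to $\I$ with functorial principalisation, which is equivariant over $S^\circ$. A log resolution of $\overline\fa$ is also one of $\fa$.
\end{proof}

Let $Z_\ell\subset U$ be the union of $U\setminus B^\circ$ and the critical values of the maps $S\to B$ arising for the integers up to $\ell$. By the theorems of Remmert and Sard, $Z_\ell$ is a nowhere dense closed analytic subset.

\begin{proposition}\label{move}
There is a null subset of $U$ containing every $Z_\ell$, whose complement we call the set of \emph{generic} points, with the following property. Let $\tau$ be parallel transport from $b_0\notin Z_\ell$ to a generic point $b_1$, along a path in $U$ over which $\W$ is smooth. Let $\fa$ be an invariant ideal of level at most $\ell$ on $W_{b_0}$.

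Then $\fa$ has an equivariant log resolution $(Y,\sum F_i)$ which deforms, within a family from Theorem \ref{bounded}, to a modification $(Y',\sum F_i')$ of $W_{b_1}$ in such a way that the map
$$\tau:\gamma+\sum a_iF_i\longmapsto\tau\gamma+\sum a_iF_i',\qquad\gamma\in H^{1,1}(W_{b_0},\R),\ a_i\in\R,$$
\begin{enumerate}[(i)]
\item is a limit of parallel transports in that family;
\item takes nef classes to nef classes, and K\"ahler classes to K\"ahler classes;
\item does not increase volumes.
\end{enumerate}
\end{proposition}

By (i), the map $\tau$ preserves canonical classes and the numbers in (P1) and (P5).

\begin{proof}
For each of the countably many families, let $\Sigma\subset S$ be a null set containing $S\setminus S^\circ$ and the exceptional sets of (P2). By Fubini's theorem, for almost every $b_1$ no component of a fibre $S_{b_1}$ lies in $\Sigma$. We require this of generic points.

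Let $s_0\in S^\circ$ give a log resolution of $\fa$. Approximate the path by paths in $U\setminus Z_\ell$ with the same endpoints. Over this set $S$ is a smooth fibre bundle, so these paths lift, starting at $s_0$. After passing to a subsequence the lifts end in the same component of $S_{b_1}$, and we continue them within it to one point $s_1\notin\Sigma$. Perturb them into $S^\circ$, by amounts tending to zero. Passing to a further subsequence, they induce the same bijection between the components of the divisors. Their parallel transports $\tau_j$ converge to $\tau$ on the classes considered, which proves (i).

By (P2) each $\tau_j$ preserves K\"ahler classes, so $\tau$ preserves nef classes. The maps $\tau$ and $\tau_j$ have the same image, so $\tau\A'$ is K\"ahler for some $\A'$. If $\A$ is K\"ahler, then so is $\tau\A=\tau(\A-\epsilon\A')+\epsilon\tau\A'$, taking $\epsilon$ small. This proves (ii).

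For (iii), we claim that in any smooth family of K\"ahler manifolds over a manifold, transport starting outside a certain null set does not decrease volumes. Cover the base by countably many balls to which (i) and (ii) apply, with the trivial torus, and remove their non-generic points. Consider a path within one ball between remaining points, and a big class $\gamma$. If $\gamma-aD_\fa$ is nef, its transport is nef with the same top self-intersection, and differs from $\tau\gamma$ by an effective divisor. So $\vol(\tau\gamma)\geq\vol(\gamma)$ by (P3). An arbitrary path starting at a remaining point is a limit of concatenations of such paths, and upper semicontinuity gives the claim.

Enlarge each $\Sigma$ by the null set of the claim for the family $\Y$ over $S^\circ$. Reversing the paths above gives $\vol(\tau_j\A)\leq\vol(\A)$, and (iii) follows by continuity.
\end{proof}

\subsection{Instability is detected at bounded level}\label{sec:detect}
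From now on, a \emph{family} is a proper morphism $\pi:\X\to B$ of reduced spaces, smooth with connected $n$-dimensional fibres over a Zariski open set $B^\circ$, of one of two types.
\begin{enumerate}
\item[(A)] The map $\pi$ is smooth with K\"ahler fibres over all of $B$. Every K\"ahler class on a fibre is called \emph{admissible}.
\item[(B)] Each fibre over $B^\circ$ has one prescribed class, called \emph{admissible}. Locally over $B$, these classes are induced by a K\"ahler form on $\X$.
\end{enumerate}
Both types are preserved by base change.

In this subsection $B$ is a ball, $B^\circ$ is dense, $U\Subset B$ is a smaller ball, and $T$ acts meromorphically. After shrinking $B$ slightly, we may assume that $\X$ is a manifold with a relative K\"ahler form. In type (A) this follows from Kodaira--Spencer stability. In type (B) we resolve the closure of $\pi^{-1}(B^\circ)$. The resolution has a K\"ahler form inducing the admissible classes, since its exceptional divisors lie over $B\setminus B^\circ$.

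We apply Section \ref{sec:bounded} both to $\W=\X$ with the trivial torus, and to $\W=\X\times\pr^1$ with $T\times S^1$. The set $Z_\ell$ is now the union of the two resulting sets, and a generic point is one which is generic for both.

Cutting off $\log|z-x|^2$ in finitely many charts of $\X$ gives an $\epsilon_0>0$ such that
\begin{equation}\label{seshadri}
[\omega_b]-\epsilon_0D_{\mathfrak m_x}\text{ is nef for all $b\in U\cap B^\circ$ and $x\in X_b$.}
\end{equation}
Next we record that Demailly's regularisation \cite{Dem} is uniform in the family.

\begin{lemma}\label{demailly}
There is a constant $C_0$ with the following property. Let $b\in U\cap B^\circ$, and let $\Theta$ be a closed positive $(1,1)$-current on $W_b$ with multiplier ideal $\fa$. In type (B), assume that $[\Theta]$ is induced by a closed $(1,1)$-form on $\W$. Then on a log resolution of $\fa$ we have $\Theta\geq[D_\fa]$, and $[\Theta]+C_0[\omega_b]-D_\fa$ is nef.
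\end{lemma}

\begin{proof}
The first assertion is the usual consequence of the Ohsawa--Takegoshi theorem \cite{Dem}. For the second, take finitely many coordinate balls $U_j'\Subset U_j''\Subset U_j$ in $\W$, with the $U_j'$ covering the preimage of $\overline U$. In type (A), choose coordinates in which the projection is linear. In both types, $\Theta$ has potentials $\phi_j$ on $U_j\cap W_b$. Moreover $\phi_k-\phi_j=2\operatorname{Re}g$, with $g$ holomorphic, on the intersection of $W_b$ with a ball of fixed radius about any $x\in U_j''\cap U_k''\cap W_b$.

Let $K_j$ be the Bergman density of holomorphic top-degree forms on the Stein manifold $U_j\cap W_b$, with weight $e^{-\phi_j}$. It is locally comparable with $|\fa|^2$. Given such a form $f$, cut off $e^gf$ inside the ball about $x$. Correct the result on $U_k\cap W_b$ by H\"ormander's theorem, with weight $\phi_k+d\log|z-x|^2+|z|^2$, where $d=\dim W_b$. The correction vanishes at $x$. For top-degree forms the estimate involves no curvature of $W_b$, so its constant depends only on the charts.

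It follows that the functions $w_j=\log(K_j/\mu_b)-\phi_j$ satisfy $|w_j-w_k|\leq C$ on $U_j''\cap U_k''\cap W_b$, with $C$ independent of $b$ and $\Theta$. Here $\mu_b$ is the volume form given by a fixed smooth metric on $K_{\W/B}$, and we compare the $w_j$ after adding a local potential of $\Theta$.

Choose cutoffs $\chi_j$ supported in $U_j''$ and equal to one on $U_j'$. Set $w=\max_j(w_j+(C+1)\chi_j)$, where at each point $j$ runs over the $U_j''$ containing it. For a fixed $C_0$, the current $\Theta+C_0\omega_b+dd^cw$ is positive, with local potentials $\log|\fa|^2$ up to bounded terms. Subtracting $[D_\fa]$ leaves a positive current with bounded potentials, whose class is nef.
\end{proof}

Call a class $\alpha$ on $X_b$ \emph{$\kappa$-bounded} if $\alpha-\kappa^{-1}[\omega_b]$ and $\kappa[\omega_b]-\alpha$ are K\"ahler.

\begin{proposition}\label{destabilise}
Fix $\kappa,L\geq1$. For every sufficiently large $\beta$ there is an $\ell$ with the following property. Let $b\in U\cap B^\circ$, and let $\alpha$ be an admissible $\kappa$-bounded class on $X_b$ which is not $T$-stable. Then there is an invariant ideal on $X_b\times\pr^1$, of level at most $\ell$ and cosupported over $t=0$, each of whose equivariant log resolutions underlies a model with
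$$M_\beta(Y,\A)\leq3,\qquad N(Y,\A)\leq1,\qquad J(Y,\A)\geq L-1.$$
\end{proposition}

\begin{proof}
Take a K\"ahler form in $\alpha$ dominating $\kappa^{-1}\omega_b$, and the volume form given by a fixed metric on $K_{\X/B}$. Average the former, and the logarithm of the latter, over $T$. This gives $\omega$ and $\mu$ satisfying \eqref{cbound} with $c$ independent of $b$ and $\alpha$. Indeed, \eqref{seshadri} bounds the Lelong numbers by $\epsilon_0^{1-n}\alpha\cdot[\omega_b]^{n-1}$. In what follows, the constants $C_1,C_2,p,\lambda,k$ are independent of $b$ and $\alpha$, while $O(1)$ means bounded as $s\to\infty$.

Let $\beta\geq1$ be large enough for Proposition \ref{quant}(i) with $\eta=1/L$, and take the ray of Proposition \ref{criterion}(ii). The measures $\nu_s=\MA(\phi_s)$ satisfy $\Ent(\nu_s)\leq C_1s+O(1)$, since $|R|\leq CJ$.

We first truncate the ray. Choose $p\geq\max(1,2\beta C_1)$ and an integer $\lambda\geq(n+1)(2cp)^nL$, and put $\Phi_s=\max(\phi_s,-\lambda s)$. By Lemma \ref{MT},
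$$\int e^{p(\Phi_s-\phi_s)}d\mu\leq\mu(X_b)+e^{-p\lambda s}\int e^{-p\phi_s}d\mu=O(1).$$
So \eqref{entropy} gives
\begin{equation}\label{truncate}
\int(\Phi_s-\phi_s)\,d\nu_s\leq\frac s{2\beta}+O(1).
\end{equation}

On $|t|<1$ we have $\lambda\log|t|^2\leq\Phi\leq0$. Extend $\Phi$ by $\lambda\log|t|^2$ on $|t|\geq1$. Then $\omega+dd^c\Phi$ is positive on $X_b\times\C$, and extends smoothly across $t=\infty$ to a current $\Theta$ in the class $\alpha+\lambda h$.

Let $\fa$ be the multiplier ideal of $k\Theta$, for an integer $k$ chosen below. It is invariant and contains $t^{k\lambda}$. By Lemma \ref{demailly}, its level is bounded in terms of $k$, $\kappa$ and $\lambda$. Also, for a fixed $C_2\geq1$, the class $(k+C_2-1)(\alpha+\lambda h)-D_\fa$ is nef on any log resolution $Y$. Add to $D_\fa/(k+C_2)$ a small effective exceptional divisor whose negative is relatively ample. We obtain a K\"ahler class $\A=\alpha+\lambda h-D$ with
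$$\frac{D_\fa}{k+C_2}\leq D\leq\frac{D_\fa}k\leq\lambda Y_0.$$

Let $\Psi$ be the associated potential. Since $k\Theta\geq[D_\fa]$, we may add a constant so that, on $|t|\leq1$,
$$\Phi\leq\Psi\leq\frac1k\log|\fa|^2+\frac{C_2\lambda}ks+O(1).$$
By definition $|\fa|^2e^{-k\Phi}$ is integrable. So, along a sequence $s\to\infty$,
$$\log\int e^{k(\Psi_s-\Phi_s)}d\mu\leq(C_2\lambda+1)s.$$
Choose $k\geq2\beta(C_1+C_2\lambda+1)$. Then \eqref{entropy} and \eqref{truncate} give, along this sequence,
$$0\leq E(\Psi_s)-E(\phi_s)\leq\int(\Psi_s-\phi_s)\,d\nu_s\leq\frac s\beta+O(1).$$
Hence $J(\Psi_s)\geq(L-1)s-O(1)$, and $N(\Psi_s)\leq s+O(1)$ by \eqref{Nbound}. Proposition \ref{quant}(i) with $f=\Psi_s$ gives $M_\beta(\Psi_s)\leq2s+O(1)$. Lemma \ref{slopes} completes the proof.
\end{proof}

\begin{corollary}\label{key}
Let $b_1\in U$ be generic, and let $\alpha_1$ be an admissible $T$-stable class on $X_{b_1}$. For every $\kappa$ there is an $\ell$ such that each $\kappa$-bounded class obtained by transporting $\alpha_1$ within $U$ to a point outside $Z_\ell$ is $T$-stable.
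\end{corollary}

\begin{proof}
Take $\sigma$ and $\Lambda$ from Proposition \ref{quant}(ii) for $\alpha_1$, and choose $L$ with $\sigma(L-1)>3+\Lambda$. Choose $\beta$ large enough for both Proposition \ref{quant}(ii) and Proposition \ref{destabilise}, and let $\ell$ be given by the latter.

Suppose that a class $\alpha_0$ as in the statement is not $T$-stable. Apply Proposition \ref{move} to its destabilising ideal and the reversed path. This gives a model $(Y,\A)$ of $\alpha_0$, and a K\"ahler class $\tau\A$ on a modification $Y'$ of $X_{b_1}\times\pr^1$. Throughout the deformation $h$ restricts to zero on each $F_i$, so $F_i$ lies over a single point of $\pr^1$. By $S^1$-invariance and continuity this point is $0$. Thus $(Y',\tau\A)$ is a model of $\alpha_1$.

The map $\tau$ preserves $V$, $V_\beta$, $J$ and $N$, and by Proposition \ref{move}(iii) it does not increase $M_\beta$. Taking slopes in Proposition \ref{quant}(ii) and using Lemma \ref{slopes}, we get
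$$3+\Lambda\geq M_\beta(Y',\tau\A)+\Lambda N(Y',\tau\A)\geq\sigma J(Y',\tau\A)\geq\sigma(L-1).$$
This contradicts the choice of $L$.
\end{proof}

In type (A) a transported class need not be K\"ahler. Fact (P2) only controls this outside countably many analytic sets, so we need the following refinement.

\begin{lemma}\label{kahler}
In type (A), let $\alpha_1$ be a K\"ahler class over a generic point $b_1\in U$. There are $\kappa$ and $\ell$ such that its transport $\alpha_0$ along the segment to any $b_0\in U\setminus Z_\ell$ is $\kappa$-bounded.
\end{lemma}

\begin{proof}
Transport along segments is uniformly bounded, which gives the upper bound. Write $H=[\omega_{b_0}]$, and let $\tau$ be the transport back to $b_1$. Choose $\epsilon>0$, independent of $b_0$, with $\tau(\alpha_0-3\epsilon H)$ K\"ahler. Put $\gamma=\alpha_0-2\epsilon H$. Proposition \ref{move} for the unit ideal gives $\vol(\gamma)\geq\vol(\tau\gamma)=\gamma^n>0$.

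Let $\Theta\in\gamma$ be a positive current with minimal singularities, and fix $k_0\geq C_0/\epsilon$. If $k_0\Theta$ has trivial multiplier ideal, then $\alpha_0-\epsilon H$ is nef by Lemma \ref{demailly}, and we are done.

Otherwise, by Skoda's lemma, $\Theta$ has Lelong number at least $1/k_0$ at some point $x$. Put $\delta=\min(1/2k_0,\epsilon\epsilon_0)$. For $k\geq2nk_0$, the multiplier ideal $\fa$ of $k\Theta$ vanishes at $x$ to order at least $k/k_0-n\geq k\delta$. Fix such a $k$, independent of $b_0$, so large that $\gamma'=\gamma+(C_0/k)H$ satisfies $\gamma'^n<\gamma^n+\delta^n$.

The level of $\fa\mathfrak m_x$ is bounded by some $\ell$ independent of $b_0$. If $b_0\notin Z_\ell$, apply Proposition \ref{move} to this ideal, and set
$$P=\gamma'-D_\fa/k,\qquad Q=\gamma'-\delta D_{\mathfrak m_x}.$$
The class $P$ is nef by Lemma \ref{demailly}, so $\tau P$ is nef. The class $Q-(\gamma-\epsilon H)$ is nef by \eqref{seshadri}, so $\tau Q$ is nef. Since $\tau Q-\tau P$ is effective,
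$$P^n\leq Q^n=\gamma'^n-\delta^n<\gamma^n.$$
On the other hand $\Theta\geq[D_\fa]/k$, so $P^n=\vol(P)\geq\vol(\gamma)\geq\gamma^n$. This is a contradiction.
\end{proof}

\subsection{Applications to the cscK locus}
We first treat a fixed torus.

\begin{theorem}\label{torus}
Consider a family of type (A) or (B) with a meromorphic action of $T$. The set of $b\in B^\circ$ such that $X_b$ has an admissible $T$-stable class is Zariski open in $B$. The same holds if the class is also required to have $\Fut=0$.
\end{theorem}

\begin{proof}
Call the set $O$. It is open in the Euclidean topology, by (P4) and (P5). The statement is local, and we argue by induction on $\dim B$. By resolution of singularities and Remmert's theorem, we may assume that $B$ is a connected manifold. We may also assume that $O$ is nonempty.

Cover $B$ by balls $U$ as in Section \ref{sec:detect}. If $O$ meets $U$, then it contains a generic point of $U$. Corollary \ref{key}, together with Lemma \ref{kahler} in type (A), shows that $O\supset U\setminus Z_\ell$ for some $\ell$. Here the vanishing of $\Fut$ is preserved, by (P5) applied to approximating paths in $B^\circ$. In particular $O$ meets every ball which meets $U$, and so by connectedness it meets every ball. Thus each $U\setminus O$ lies in some $Z_\ell$. It is analytic by the inductive hypothesis, applied to the family over $Z_\ell$.
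\end{proof}

\begin{proof}[Proof of Theorem \ref{cones}]
Take $T$ trivial, and cover $B$ by countably many balls $U$. Let $B'$ be the union of all their sets $Z_\ell$ and the exceptional set of (P2).

Suppose that $\alpha_0$ lies over $b_0\notin B'$ and is transported to a cscK class along some path. Divide the path into pieces, each lying in one ball. Perturb it, fixing $b_0$, so that all division points and the other endpoint lie outside $B'$ and are generic for every ball containing them. By (P4) the transport of $\alpha_0$ is still cscK. Now go back along the path one piece at a time. At each stage the class is K\"ahler by (P2), hence $\kappa$-bounded for some $\kappa$, and hence cscK by Corollary \ref{key}.
\end{proof}

To handle varying automorphism groups we use the following rigidity statement, of a kind familiar from \cite{FS}. Its proof is given at the end.

\begin{lemma}\label{extend}
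In a smooth family of compact K\"ahler manifolds over a manifold, suppose that $\dim\Autr(X_b)$ is constant. Then the action of any compact torus $T\subset\Autr(X_{b_0})$ extends to the family near $b_0$, as a subgroup of $\Autr$ of each fibre.
\end{lemma}

\begin{proof}[Proof of Theorems \ref{main} and \ref{fixed}]
Let $O$ be the set of $b\in B^\circ$ for which some admissible class contains a cscK (respectively, extremal) metric. In Theorem \ref{main} we take $B^\circ=B$. If $\dim\Autr(X_b)$ is constant, then $O$ is open in the Euclidean topology, by Lemma \ref{extend}, (P4) and (P5) on a resolution of the base. An open constructible set is Zariski open, so it remains to prove constructibility.

We use induction on $\dim B$. Resolving and localising, we may assume that $B$ is a ball, that $B^\circ$ is dense, and that there is a relative K\"ahler form. It suffices to show that either $O$ or its complement lies in a proper analytic subset.

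Suppose that $O$ does not. The Lie algebra of $\Autr(X_b)$ is the kernel of the pairing between holomorphic vector fields and holomorphic $1$-forms. By Grauert's theorem, its dimension is constant on a dense Zariski open set. This set meets $O$, so $O$ has nonempty interior.

For each $r$, consider the relative cycle space of $(\pr^1)^r\times\X\times_B\X$. Let $\mathcal G_r$ be the set of cycles over $B^\circ$ whose support, over $(\C^*)^r$, is the graph of an effective action with a fixed point. These conditions are obtained from the incidence relation by Boolean operations and quantification along fibres of proper maps. So $\mathcal G_r$ is constructible, by the Chevalley--Remmert theorem. By Lemma \ref{cycles}, the union of the $\mathcal G_r$ is then a countable union of sets $S^\circ$, each Zariski open and dense in an irreducible space $S$ which is proper over $B$.

A maximal torus of $\Autr(X_b)$ acts meromorphically on $X_b$ \cite{Fuj2}, and so defines a point of some $S^\circ$. By Baire's theorem, one of the sets $S^\circ$ arising in this way from points $b\in O$ has $S\to B$ surjective.

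Pull the family back to a resolution $\widetilde S$ of $S$. The universal cycle defines an action over the preimage of $S^\circ$. Its graph is analytic and projects properly and bijectively onto a manifold, so the action is holomorphic. It is meromorphic over $\widetilde S$ by construction. Theorem \ref{torus} now gives a nonempty Zariski open subset of $\widetilde S$ mapping into $O$. Its image is constructible and dense in $B$, and so contains the complement of a proper analytic subset. This proves constructibility.

Finally, consider a smooth polarised algebraic family. We may take its base to be reduced and affine, and embed the family in a product with projective space by a multiple of the polarisation. Apply the above to its projective closure. Chow's theorem then gives the conclusions in the algebraic Zariski topology.
\end{proof}

\begin{proof}[Proof of Lemma \ref{extend}]
Fix a $T$-invariant K\"ahler metric on $X=X_{b_0}$, with volume form $dV$. By Kuranishi's theorem, the family near $b_0$ is given by Beltrami differentials $\vartheta_b$ on $X$, holomorphic in $b$, with $\vartheta_{b_0}=0$ and $\bar\partial^*\vartheta_b=0$. It is enough to show that each $\vartheta_b$ is $T$-invariant.

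For a real vector field $\xi$, let $P_b\xi$ be the infinitesimal change of $\vartheta_b$ when the complex structure of $X_b$ is pulled back by the flow of $\xi$. Let $\mathfrak k_b$ be the space of $\xi$ such that $\bar\partial^*P_b\xi=0$, and $\int\zeta(\xi)\,dV=0$ for all holomorphic $1$-forms $\zeta$ on $X_b$. It contains $\operatorname{Lie}\Autr(X_b)$, with equality at $b_0$. The operators $\bar\partial^*P_b$ are elliptic near $b_0$, and both they and the spaces of holomorphic $1$-forms vary continuously. Hence $\dim\mathfrak k_b\leq\dim\mathfrak k_{b_0}$ near $b_0$, and the hypothesis forces $\mathfrak k_b=\operatorname{Lie}\Autr(X_b)$.

Now let $\xi\in\ft$. Its flow commutes with $\bar\partial^*$, so $\bar\partial^*P_b\xi=0$. For a closed $1$-form $\zeta$, the integral $\int\zeta(\xi)\,dV$ is unchanged when $\zeta$ is averaged over $T$. After averaging, $\zeta(\xi)$ is constant and vanishes at a fixed point, so the integral is zero. Thus $\xi\in\mathfrak k_b$, and $\xi$ is holomorphic on $X_b$.
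\end{proof}

\begin{thebibliography}{99}

\bibitem{AJL} V. Apostolov, S. Jubert and A. Lahdili, \emph{Weighted K-stability and coercivity with applications to extremal K\"ahler and Sasaki manifolds}. Geom. Topol. 27 (2023).

\bibitem{Ber} R. Berman, \emph{From Monge--Amp\`ere equations to envelopes and geodesic rays in the zero temperature limit}. Math. Z. 291 (2019).

\bibitem{BB} R. Berman and B. Berndtsson, \emph{Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics}. J. Amer. Math. Soc. 30 (2017).

\bibitem{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{K\"ahler--Einstein metrics and the K\"ahler--Ricci flow on log Fano varieties}. J. Reine Angew. Math. 751 (2019).

\bibitem{BBJ} R. Berman, S. Boucksom and M. Jonsson, \emph{A variational approach to the Yau--Tian--Donaldson conjecture}. J. Amer. Math. Soc. 34 (2021).

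\bibitem{BDL} R. Berman, T. Darvas and C. H. Lu, \emph{Convexity of the extended K-energy and the large time behavior of the weak Calabi flow}. Geom. Topol. 21 (2017).

\bibitem{BWN} R. Berman and D. Witt Nystr\"om, \emph{Complex optimal transport and the pluripotential theory of K\"ahler--Ricci solitons}. arXiv:1401.8264.

\bibitem{BLX} H. Blum, Y. Liu and C. Xu, \emph{Openness of K-semistability for Fano varieties}. Duke Math. J. 171 (2022).

\bibitem{Bou} S. Boucksom, \emph{On the volume of a line bundle}. Internat. J. Math. 13 (2002).

\bibitem{BEGZ} S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{Monge--Amp\`ere equations in big cohomology classes}. Acta Math. 205 (2010).

\bibitem{BJ} S. Boucksom and M. Jonsson, \emph{A non-Archimedean approach to K-stability, II: divisorial stability and openness}. J. Reine Angew. Math. 805 (2023).

\bibitem{BJT} S. Boucksom, M. Jonsson and A. Trusiani, \emph{Weighted extremal K\"ahler metrics on resolutions of singularities}. arXiv:2412.06096.

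\bibitem{CC} X. Chen and J. Cheng, \emph{On the constant scalar curvature K\"ahler metrics (II)---Existence results}. J. Amer. Math. Soc. 34 (2021).

\bibitem{DZ} T. Darvas and K. Zhang, \emph{A YTD correspondence for constant scalar curvature metrics}. arXiv:2509.15173.

\bibitem{Dem} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}. J. Algebraic Geom. 1 (1992).

\bibitem{DP} J.-P. Demailly and M. P\u{a}un, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}. Ann. of Math. (2) 159 (2004).

\bibitem{Der} R. Dervan, \emph{The constant scalar curvature K\"ahler condition is very general}. arXiv:2504.15195.

\bibitem{DGL} E. Di Nezza, V. Guedj and C. H. Lu, \emph{Finite entropy vs finite energy}. Comment. Math. Helv. 96 (2021).

\bibitem{Don} S. K. Donaldson, \emph{Algebraic families of constant scalar curvature K\"ahler metrics}. Surv. Differ. Geom. 19 (2015).

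\bibitem{EL} L. Ein and R. Lazarsfeld, \emph{A geometric effective Nullstellensatz}. Invent. Math. 137 (1999).

\bibitem{Fri} J. Frisch, \emph{Points de platitude d'un morphisme d'espaces analytiques complexes}. Invent. Math. 4 (1967).

\bibitem{Fuj} A. Fujiki, \emph{Closedness of the Douady spaces of compact K\"ahler spaces}. Publ. Res. Inst. Math. Sci. 14 (1978).

\bibitem{Fuj2} A. Fujiki, \emph{On automorphism groups of compact K\"ahler manifolds}. Invent. Math. 44 (1978).

\bibitem{FS} A. Fujiki and G. Schumacher, \emph{The moduli space of extremal compact K\"ahler manifolds and generalized Weil--Petersson metrics}. Publ. Res. Inst. Math. Sci. 26 (1990).

\bibitem{He} W. He, \emph{On Calabi's extremal metric and properness}. Trans. Amer. Math. Soc. 372 (2019).

\bibitem{LS} C. LeBrun and S. Simanca, \emph{Extremal K\"ahler metrics and complex deformation theory}. Geom. Funct. Anal. 4 (1994).

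\bibitem{Li} C. Li, \emph{Geodesic rays and stability in the cscK problem}. Ann. Sci. \'Ec. Norm. Sup\'er. (4) 55 (2022).

\bibitem{Loj} S. \L ojasiewicz, \emph{Introduction to complex analytic geometry}. Birkh\"auser, 1991.

\bibitem{Oda} Y. Odaka, \emph{On the moduli of K\"ahler--Einstein Fano manifolds}. arXiv:1211.4833.

\bibitem{Pau} M. P\u{a}un, \emph{Relative adjoint transcendental classes and Albanese map of compact K\"ahler manifolds with nef Ricci curvature}. Adv. Stud. Pure Math. 74 (2017).

\bibitem{RST} Y. Rollin, S. Simanca and C. Tipler, \emph{Deformation of extremal metrics, complex manifolds and the relative Futaki invariant}. Math. Z. 273 (2013).

\bibitem{Tia} G. Tian, \emph{K\"ahler--Einstein metrics with positive scalar curvature}. Invent. Math. 130 (1997).

\bibitem{Tru} A. Trusiani, \emph{A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations}, with an appendix by S. Boucksom. arXiv:2605.30063.

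\bibitem{Wlo} J. W\l odarczyk, \emph{Resolution of singularities of analytic spaces}. Proceedings of the G\"okova Geometry-Topology Conference 2008.

\bibitem{ZZ} J. Zhang and K. Zhou, \emph{On the geometry of non-collapsed polarized cscK surfaces}. arXiv:2606.02816.

\end{thebibliography}
\end{document}
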